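\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{Theo}{Theorem}
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Cor}[Theo]{Corollary}
\newtheorem{Le}[Theo]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\D}{\mathsf{D}}
\renewcommand{\S}{\mathcal{S}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\odd}{odd}
\DeclareMathOperator{\tr}{tr}

\title{Critical non-bipartite dimers: monomers, disorder variables and Ising universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the dimer model, with arbitrary positive weights, on doubly periodic planar graphs that are not bipartite, even in disguise. We prove that at every critical point all monomer correlations are asymptotic to the spin correlations of the Ising conformal field theory. In particular the two-point function decays like a positive constant times $r^{-1/4}$. We obtain the same limit for disorder variables. It therefore governs the spins of periodic planar Ising models with couplings of either sign, and the order variables of free-fermion eight-vertex models. The main tool is a minimum principle for the kernel of the Kasteleyn operator, which takes the place of correlation inequalities and exact parametrizations.
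\end{abstract}

\tableofcontents

\section{Introduction}

The dimer model describes random perfect matchings of a graph. On planar graphs it was solved with Pfaffians by Kasteleyn \cite{Kas}. It contains the planar Ising model \cite{Fisher} and the eight-vertex model at its free-fermion point \cite{FanWu}. For periodic \emph{bipartite} graphs the large-scale picture is well understood. Kenyon, Okounkov and Sheffield classified the phases \cite{KOS}. On the square lattice, the correlation of two \emph{monomers}, that is, of two vertices left unmatched, decays with exponent $1/2$ \cite{DubCR}.

Much less is known without bipartiteness. Melotti \cite{Mel} points to this as an important open problem. He gets around it for the zero-field free-fermion eight-vertex model, by a reduction to bipartite dimers that is special to that model. Solvable examples \cite{FMS,MS} suggest a general picture: non-bipartite dimers have no extended critical phase, and all their phase transitions are in the universality class of the Ising model, with the monomer in the role of the spin. We prove this for the critical correlation functions.

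Throughout the paper, $G=(V,E)$ is a simple, $2$-connected, locally finite graph embedded in the plane and invariant under $\Z^2$, with positive periodic edge weights. We write $G_N=G/N\Z^2$, and $Z(\cdot)$ for the dimer partition function. The \emph{monomer correlation} of an even set $U$ of vertices is
\[
\M(U)=\lim_{N\to\infty}\frac{Z(G_N\setminus U)}{Z(G_N)} .
\]
The weights are \emph{critical} if the characteristic polynomial $P$ has a zero on the unit torus; otherwise edge correlations decay exponentially.

It is not enough to ask that $G$ have an odd cycle. Replacing the black vertices of the honeycomb lattice by triangles creates odd cycles, but the model on the torus remains a honeycomb model. We use a strict form of Tutte's condition instead. For a finite set $X\subset V$, let $\odd(X)$ be the number of finite components of $G\setminus X$ of odd size. We call $G$ \emph{tough} if there is $\epsilon_0>0$ such that
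\begin{equation}\label{eq:tough}
\odd(X)\le(1-\epsilon_0)|X|\qquad\text{for every finite }X\subset V.
\end{equation}
The triangular lattice is tough, and so is the Fisher graph of any periodic triangulation (Section~\ref{sec:ising}). Conversely, suppose that every edge is used by some periodic matching. Then a graph that is not tough becomes bipartite when suitable odd sets of bounded size are contracted (Proposition~\ref{prop:nontough}).

Given a Euclidean norm $|\cdot|$ on $\R^2$, the spin correlations of the Ising conformal field theory are
\begin{equation}\label{eq:S}
\S(u_1,\dots,u_{2n})=\Bigg(2^{-n}\sum_{\substack{s\in\{\pm1\}^{2n}\\ s_1+\dots+s_{2n}=0}}\ \prod_{i<j}|u_i-u_j|^{s_is_j/2}\Bigg)^{1/2}.
\end{equation}
We say that points are \emph{$\delta$-separated at scale $L$} if their mutual distances lie in $[\delta L,L]$. Our main result is the following.

\begin{Theo}\label{theo:main}
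Let $G$ be tough, with critical weights. There are a Euclidean norm on $\R^2$ and a periodic function $a:V\to(0,\infty)$ with the following property. For every $n\ge1$ and $\delta>0$, uniformly over vertices $u_1,\dots,u_{2n}$ that are $\delta$-separated at scale $L\to\infty$,
\[
\M(u_1,\dots,u_{2n})=\Big(\prod_{j=1}^{2n}a(u_j)\Big)\,\S(u_1,\dots,u_{2n})\,\big(1+O(L^{-1/3})\big).
\]
In particular $\M(u,v)\sim a(u)a(v)|u-v|^{-1/4}$.
\end{Theo}

The square of the norm of $(x_1,x_2)$ is the Hessian of $P$ at its zero, evaluated at $(-x_2,x_1)$, up to a constant.

Monomers have dual partners that sit on faces. Join faces $\phi_1,\dots,\phi_{2n}$ in pairs by dual paths. The \emph{disorder correlator} $\D(\phi_1,\dots,\phi_{2n})$ is the limit on $G_N$ of the expectation of $(-1)^k$, where $k$ is the number of crossings between these paths and the dimers. Only its sign depends on the paths.

\begin{Theo}\label{theo:dis}
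Under the same assumptions there is a periodic function $a^*\ge0$ on the faces, not identically zero, such that for $\delta$-separated faces at scale $L\to\infty$,
\[
|\D(\phi_1,\dots,\phi_{2n})|=\Big(\prod_{j=1}^{2n}a^*(\phi_j)+o(1)\Big)\,\S(\phi_1,\dots,\phi_{2n}).
\]
\end{Theo}

\begin{Cor}\label{cor:ising}
Consider a critical zero-field Ising model on a connected periodic planar graph, with periodic real couplings of arbitrary signs. Its spin correlations satisfy the asymptotics of Theorem~\ref{theo:dis}. For a ferromagnet all the amplitudes are positive. The asymptotics also hold for the order variables of any critical free-fermion eight-vertex model with positive periodic weights on a periodic quadrangulation.
\end{Cor}

The measures, and the meaning of criticality for these models, are specified in Section~\ref{sec:ising}. Some amplitudes $a^*$ can vanish, for instance that of a spin with no couplings.

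For the square-lattice Ising model the exponent $1/4$ was derived by Wu \cite{Wu}. Convergence of all spin correlations is due to Dubédat \cite{DubB} and to Chelkak, Hongler and Izyurov \cite{CHI}, and was extended to isoradial graphs in \cite{CIM}. For periodic ferromagnets, Chelkak \cite{Che} proved the convergence of FK interfaces. These works rely on ferromagnetic positivity, and most of them on explicit discrete holomorphic functions. Renormalization treats small perturbations of the square-lattice model \cite{GGM}. For non-bipartite dimers, monomer correlations have been computed on particular lattices \cite{FMS,BE}. Frustrated Ising models with spectral curves of genus one and Newton polygons of non-bipartite graphs are studied in \cite{dTR,Bos}. We know of no earlier result that gives the exponent, or the limit, for general weights. We do not treat bounded domains or near-critical weights.

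\medskip

The proof has three parts. First, if $f$ is in the kernel of the Kasteleyn operator $K$, then $K(x,y)f(x)f(y)$ is the gradient of a function $H_f$ on the faces. This is the analogue of Smirnov's primitive of the square \cite{Smi}. For general weights $H_f$ is not sub- or superharmonic in any sense known to us. We show by a combinatorial count that it still cannot attain its minimum. The use of Kasteleyn signs to forbid extrema has a bipartite precedent in T-graphs \cite{KS}. A first consequence describes the critical points.

\begin{Theo}\label{theo:node}
If $G$ is tough, then $P\ge0$ on the unit torus and it has at most one zero there. Such a zero is one of the four real points, the kernel at this point has dimension two, and the Hessian of $P$ is positive definite.
\end{Theo}

This statement is conjectured in \cite{KSW}. For ferromagnetic Ising weights it is known \cite{Li,CDC}.

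Second, a monomer turns the kernel of $K$ into holomorphic spinors with a branch point. The type of singularity allowed there, and the absence of states bound to the monomer, depend on the lattice. The minimum principle settles both questions.

Third, as in \cite{DubCR,CHI}, we compute the logarithmic derivative of $\M$ with respect to the position of one monomer. A determinant identity, in the spirit of tau functions \cite{Pal}, expresses it through the inverse Kasteleyn matrix far from all monomers. No explicit lattice function is then needed.

\subsection*{Outline of the paper}

Section~\ref{sec:def} fixes the notation. Section~\ref{sec:min} proves the minimum principle and Theorem~\ref{theo:node}. Section~\ref{sec:bulk} relates the critical Kasteleyn operator to holomorphic functions. Section~\ref{sec:defects} constructs its inverse in the presence of monomers and proves convergence with a rate. Theorems~\ref{theo:main} and~\ref{theo:dis} are proved in Section~\ref{sec:corr}, and Corollary~\ref{cor:ising} in Section~\ref{sec:ising}. The appendices deal with the limit on tori and with graphs that are not tough.

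\section{Definitions}\label{sec:def}

\subsection{The Kasteleyn operator}

A \emph{Kasteleyn orientation} gives every face an odd number of clockwise edges. After passing to a sublattice of index two if needed, the vertex set $V_1$ of $G_1$ has even size, and $G$ has a periodic Kasteleyn orientation \cite{CR}. We let $K(x,y)=-K(y,x)$ be the weight of the edge $xy$ when it is directed from $x$ to $y$, and $K(x,y)=0$ for non-adjacent vertices. A \emph{gauge change} conjugates $K$ by a diagonal matrix of signs. It preserves the Kasteleyn property. We use two classical facts \cite{Kas,CR}.

\begin{itemize}
\item[(K1)] Let $Q$ be a bounded face of a finite connected subgraph of a plane graph with a Kasteleyn orientation. The number of clockwise edges along the boundary walk of $Q$, plus the number of vertices inside $Q$, is odd.
\item[(K2)] Let a graph with a Kasteleyn orientation be cellularly embedded in the torus. Split its partition function $Z$ into four terms $Z_h$ according to homology modulo $2$. The four Pfaffians with periodic or antiperiodic boundary conditions are the numbers $\pm(Z-2Z_h)$.
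\end{itemize}

A function $f$ on vertices is a \emph{solution} on a set if $Kf=0$ there. Functions are real unless we say otherwise. A \emph{Bloch function} of momentum $k\in\R^2$ is a complex function with $F(x+e)=e^{ik\cdot e}F(x)$ for $e\in\Z^2$. On such functions $K$ acts by the anti-Hermitian matrix
\[
\hat K(k)_{xy}=\sum_{e\in\Z^2}K(x,y+e)\,e^{ik\cdot(y+e-x)},\qquad x,y\in V_1 .
\]
We view $P(k)=\det\hat K(k)$ as a function on the torus $(\R/2\pi\Z)^2$. It is real and even. The \emph{real points} are those of $\{0,\pi\}^2$. There $\hat K$ is conjugate to a real antisymmetric matrix, so by Theorem~\ref{theo:node} and (K2) the weights are critical exactly when $Z_h=Z/2$ on $G_1$ for some $h$.

\subsection{Cuts and spinors}

A \emph{cut} is a finite or semi-infinite path in the dual graph. \emph{Twisting} $K$ along a cut changes the sign of each entry whose edge is crossed an odd number of times. Systems of cuts with the same endpoints give the same operator up to gauge. We regard a function on which a twisted operator acts as a \emph{spinor}: a function on the double cover ramified at the endpoints, with opposite values on the two sheets. On a disc that avoids the endpoints, the twisted operator is then $K$ itself.

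Let $U$ be an even set of vertices that are far apart. Choose a face at each of them, and join these faces in pairs by cuts $\gamma$. We write $K^\gamma$ for the twisted operator, and $K_U$ for $K^\gamma$ with the rows and columns of $U$ replaced by those of the identity. For a single vertex $u$ we define $K_u$ in the same way, with a cut going to infinity. By (K1), $K_U$ and $K_u$ restrict to Kasteleyn matrices of $G\setminus U$ and $G\setminus u$.

\section{The minimum principle}\label{sec:min}

\subsection{Statement and proof}

Let $\Gamma$ be $G$ or $G\setminus u$, and let $K$ denote its Kasteleyn matrix. The flow
\[
\theta_f(x,y)=K(x,y)f(x)f(y)
\]
is antisymmetric, and it has zero divergence wherever $f$ is a solution. If $f$ is a solution everywhere, there is a function $H_f$ on faces, unique up to a constant, that increases by $\theta_f(x,y)$ from the left to the right of the directed edge $xy$.

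\begin{Le}\label{le:min}
Let $G$ be tough, $f$ a function on the vertices of $\Gamma$, and $\Phi$ a non-empty set of faces. Suppose that $f$ is a solution at every vertex of these faces. Suppose also that $\theta_f(x,y)\ge0$ whenever the face on the left of $xy$ is in $\Phi$, with equality only if the face on the right is in $\Phi$ too. Then $f=0$.

In particular, if $f$ is a non-zero solution on $\Gamma$, then $H_f$ does not attain its infimum.
\end{Le}

\begin{proof}
By a gauge change we assume $f\ge0$. Let $S=\{f>0\}$. If a zero of $f$ lies on a face of $\Phi$, then all the faces around it are in $\Phi$. No face of $\Phi$ has all its vertices in $S$, since its edges would all be counterclockwise. Let $N$ be the set of zeros that lie on a face of $\Phi$ and have a neighbour in $S$. If $N$ is empty, the faces of $\Phi$ carry only zeros, and $f=0$ by connectedness. So we assume $N\neq\emptyset$ and look for a contradiction.

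\emph{An auxiliary graph.} Call an edge between $N$ and $S$ a \emph{spoke}, of \emph{type} $1$ if it points to $N$ and of type $0$ otherwise. Let $d(n)$ be the number of spokes at $n\in N$. Both types occur at $n$, because $Kf(n)=0$.

An \emph{arc} is a piece $n,s_1,\dots,s_m,n'$ of the counterclockwise boundary of a face of $\Phi$, with $m\ge1$, $s_i\in S$ and $n,n'\in N$. Each side of a spoke belongs to exactly one arc. For every arc, draw a \emph{chord} from $n$ to $n'$ inside the face and close to the arc. The chords form a plane graph $\mathcal G$ on $N$, which crosses no edge of $\Gamma$. The degree of $n$ in $\mathcal G$ is $2d(n)$. The corners of $\mathcal G$ at $n$ are alternately \emph{thin}, containing one spoke, and \emph{wide}, lying between two consecutive spokes. The side of a chord that faces its arc ends in two thin corners, and the other side in two wide corners. So the corners along a boundary walk of $\mathcal G$ are all thin or all wide. Call a wide corner \emph{bad} if its two spokes have the same type. There are at most $d(n)-2$ bad corners at $n$.

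\emph{Parity.} Orient each chord so that $\Gamma\cup\mathcal G$ has a Kasteleyn orientation. The edges $s_is_{i+1}$ of an arc are counterclockwise. If its two spokes have types $t,t'$, they contribute $t+1-t'$ clockwise edges. Hence the chord is clockwise for the side facing the arc if and only if $t\ne t'$. It follows that a closed thin boundary walk has an even number of clockwise chords. For a closed wide walk, this number has the parity of the number of bad corners.

\emph{Counting.} Let $X$ be a ball of radius $r$ in a component of $\mathcal G$, and $\partial X$ the set of its vertices at distance exactly $r$ from the centre. The subgraph induced on $X$ is connected and has at least $\sum_{X}d(n)-C|\partial X|$ edges. By Euler's formula it has at least $\sum_X d(n)-|X|+1-C|\partial X|$ bounded faces. Discard those with a corner at $\partial X$ and those with a bad corner. At least $|X|+1-C'|\partial X|$ faces remain.

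By (K1), each remaining face contains an odd number of vertices of $\Gamma$. These vertices form a union of components of $\Gamma\setminus X$, so one of these components is odd. On the other hand, \eqref{eq:tough} applied to $X$ or $X\cup\{u\}$ shows that $\Gamma\setminus X$ has at most $(1-\epsilon_0)(|X|+1)$ odd components. Thus $C'|\partial X|\ge\epsilon_0(|X|+1)$ for every $r$, and $|X|$ grows exponentially. But chords have bounded length, so $|X|=O(r^2)$.
\end{proof}

\subsection{The spectral curve}

\begin{proof}[Proof of Theorem~\ref{theo:node}]
Let $\mathcal B$ be the real span of the real and imaginary parts of all Bloch solutions. For $f,g\in\mathcal B$, let $J(f,g)\in\R^2$ be the mean, over the translates of the fundamental domain, of
\[
\sum_{x\in V_1}\sum_{y}K(x,y)f(x)g(y)\,(y-x).
\]
This form is symmetric, and we write $J(f)=J(f,f)$.

\emph{We have $J(f)\ne0$ for $f\neq0$.} The flow $\theta_f$ is a finite sum of divergence-free flows, each multiplied by a character under translations. A term with a non-trivial character has a bounded primitive. The invariant term has a primitive that is linear plus periodic, and its slope is $J(f)/2$ turned by a right angle. So $H_f$ is bounded if $J(f)=0$. Translate $f$ along a sequence of faces minimizing $H_f$, and extract a subsequence along which the finitely many characters converge. The limit is a non-zero solution whose function $H$ attains its infimum. This contradicts Lemma~\ref{le:min}.

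\emph{Currents cannot all point the same way.} Suppose that $P$ has a zero $k_0$. For a Bloch solution $F$ of momentum $k$,
\[
\big\langle F,\nabla_k(-i\hat K)F\big\rangle=J(\Re F)+J(\Im F).
\]
Let $\mathcal W\subset\R^2$ be the compact set of these vectors, over all Bloch solutions of unit norm. Then $0$ is in the convex hull of $\mathcal W$. Otherwise some $\xi\in\Z^2$ is positive on $\mathcal W$. Along the closed loop $k_0+t\xi$, $t\in[0,2\pi]$, every analytic eigenvalue branch of $-i\hat K$ then has positive derivative at each of its zeros. The number of positive eigenvalues would increase over one period, which is absurd.

\emph{Conclusion.} Thus $\sum J(f_i)=0$ for finitely many non-zero $f_i\in\mathcal B$. Brickman's theorem \cite{Bri} says that a pair of real quadratic forms maps the unit sphere of $\R^d$, $d\ge3$, onto a convex set. If $\dim\mathcal B\ge3$, we apply it to a subspace containing the $f_i$ and find $f\ne0$ with $J(f)=0$, which is excluded. Each real zero, and each pair $\pm k$ of non-real zeros, contributes a positive even number to $\dim\mathcal B$. Hence $\dim\mathcal B=2$. If the zeros were a non-real pair, $\mathcal W$ would be a single non-zero vector. So $k_0$ is real, it is the only zero, and its kernel has dimension two.

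On $\mathcal B$, the two components of $J$ have no common non-trivial zero, and no form $k\cdot J$ is definite. Then $k\cdot J$ is indefinite for all $k\ne0$. Indeed, a semidefinite form in the pencil has a null vector on which a second form of the pencil does not vanish. Adding a small multiple of that second form, with the right sign, would give a definite one. Finally $P(k_0+k)=-c\det(k\cdot J)+O(|k|^3)$ with $c>0$, so the Hessian is positive definite. The function $P$ has constant sign off its zero, and it is a square at the real points. Hence $P\ge0$.
\end{proof}

\section{The critical Kasteleyn operator}\label{sec:bulk}

From now on $G$ is tough and the weights are critical. A gauge change moves the zero of $P$ to $k=0$, so that $\mathcal B$ is the space of periodic solutions. Constants may depend on the weighted graph, on $n$ and on $\delta$.

\subsection{The inverse matrix}

Let
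\[
K^{-1}(x,y)=\frac1{4\pi^2}\int_{[-\pi,\pi]^2}e^{ik\cdot(x-y)}\,\hat K(k)^{-1}_{xy}\,dk .
\]

\begin{Le}\label{le:green}
There are a real-linear identification of $\R^2$ with $\C$, a periodic complex solution $\eta$ whose real and imaginary parts span $\mathcal B$, and $\kappa\in\{i,-i\}$, such that
\begin{equation}\label{eq:green}
K^{-1}(x,y)=\Re\frac{\kappa\,\eta_x\eta_y}{x-y}+O(|x-y|^{-2}).
\end{equation}
The error term changes by $O(|x-y|^{-3})$ when $x$ is moved by a fixed lattice vector. Moreover $J(\eta,\bar\eta)=0$, and $J(\eta,\eta)\cdot\nabla$ is a non-zero multiple of $\bar\partial$.
\end{Le}

\begin{proof}
A plane of indefinite binary forms is annihilated by a positive definite tensor. This gives $\eta$ with $J(\eta,\bar\eta)=0$, where $J$ is extended bilinearly. The vector $j=J(\eta,\eta)\in\C^2$ has independent real and imaginary parts. We identify $x\in\R^2$ with $x_1j_2-x_2j_1\in\C$, so that $j\cdot\nabla$ is a multiple of $\bar\partial$. The Schur complement of $\hat K(k)$ on $\mathcal B$ is $ik\cdot J+O(|k|^2)$. Hence, near $k=0$,
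\[
\hat K(k)^{-1}=\frac{\eta\otimes\eta}{ik\cdot j}+\frac{\bar\eta\otimes\bar\eta}{ik\cdot\bar j}+r(k),\qquad \partial^\alpha r=O(|k|^{-|\alpha|}).
\]
The first two terms give the main term of \eqref{eq:green}, with some $\kappa\neq0$. A dyadic decomposition and integration by parts bound the contribution of $r$ by $O(|x-y|^{-2})$, and that of $(e^{ik\cdot e}-1)r$ by $O(|x-y|^{-3})$. We rescale $\eta$ to get $\kappa=\pm i$.
\end{proof}

We keep this identification, so vertices and lattice vectors are complex numbers. It defines the norm of Theorem~\ref{theo:main}. Replacing $\eta$ by $i\eta$ changes the sign of $\kappa$; we fix this choice in Section~\ref{sec:regular}. The following formulas are proved in Appendix~\ref{app:torus}.

\begin{Prop}\label{prop:det}
For vertices, or faces, that are far enough apart, the limits $\M$ and $\D$ exist, and
\[
\M(U)^2=\det\big(I+(K_U-K)K^{-1}\big),\qquad \D^2=\det\big(I+(K^\gamma-K)K^{-1}\big).
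\]
\end{Prop}

All determinants in this paper are of finite-rank perturbations of the identity.

\subsection{Holomorphic approximation}

A \emph{cutoff at scale $R$} is a smooth function $\chi$, equal to $1$ on a disc and to $0$ outside a concentric disc, both of radius comparable to $R$, with derivatives of order $j$ bounded by $CR^{-j}$. The commutator $[K,\chi]$ is supported on an annulus and has entries $O(1/R)$.

\begin{Le}\label{le:local}
Suppose that $|f|\le1$ and $|Kf|\le\epsilon/R$ on a disc of radius $R$. On the concentric disc of radius $R/2$ there is a holomorphic function $\psi=O(1)$ with
\[
f=\Re(\eta\psi)+O(\epsilon+1/R).
\]
If $\epsilon=0$, then also $f(x+e)-f(x)=\Re(\eta_x\,e\,\psi'(x))+O(R^{-2})$ for each fixed lattice vector $e$.
\end{Le}

\begin{proof}
Take a cutoff supported in the disc and equal to $1$ up to radius $3R/4$. Write $\chi f=K^{-1}[K,\chi]f+K^{-1}(\chi Kf)$. The last term is $O(\epsilon)$. To the first we apply Lemma~\ref{le:green}, with $\psi(z)=\kappa\sum_y\eta_y([K,\chi]f)(y)/(z-y)$.
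\end{proof}

Since $\Re\eta$ and $\Im\eta$ are independent, $f$ determines $\psi$ up to the same error. The lemma shows that bounded solutions on $G$ are periodic, so a solution that tends to $0$ vanishes. Consequently, if $f$ tends to $0$ at infinity and is a solution for $|x|\ge R$, then $(1-\chi)f=-K^{-1}[K,\chi]f$ for a suitable cutoff, and
\begin{equation}\label{eq:ext}
|f(x)|\le C\frac R{|x|}\max_{R\le|y|\le3R}|f(y)|\qquad(|x|\ge4R).
\end{equation}

Next we define the \emph{flux} of two functions, or two spinors, by
\begin{equation}\label{eq:W}
W_\chi(f,g)=-\sum_{x,y}f(x)\,[K,\chi](x,y)\,g(y)=\sum_x\chi\,(f\,Kg+g\,Kf).
\end{equation}
The same identity holds for twisted operators and functions that vanish on the deleted vertices.

\begin{Le}\label{le:flux}
Let $\chi$ be a cutoff at scale $R$. Suppose that $f=\Re(\eta\psi)+O(\epsilon)$ and $g=\Re(\eta\varphi)+O(\epsilon)$ on its annulus, where $\epsilon\le1$ and $\psi,\varphi$ are holomorphic and bounded by $1$ on a proportionally larger annulus. Then
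\[
W_\chi(f,g)=\Re\frac1{2\pi i\kappa}\oint\psi\varphi\,dz+O(1+\epsilon R).
\]
\end{Le}

\begin{proof}
Freeze $\psi$, $\varphi$ and $\nabla\chi$ on each fundamental domain, and use $J(\eta,\bar\eta)=0$. Up to the stated error, the sum is the real part of a constant times $\int\psi\varphi\,\bar\partial\chi$, hence of a constant times $\oint\psi\varphi\,dz$. To find the constant, take $f\in\mathcal B$ and $g=K^{-1}(\cdot,y)$, for which $W_\chi(f,g)=f(y)$.
\end{proof}

\subsection{Spinors near a branch point}

\begin{Le}\label{le:neck}
Let $f$ be a spinor ramified around $0$, which is a solution with $|f(x)|\le|x|^{-1/2}$ on $r\le|x|\le R$. Here $r$ is at least a large constant and $R\le\infty$. There is a complex number $c=O(1)$ such that on this annulus
\[
\big|f(x)-\Re(\eta_x\,c\,x^{-1/2})\big|\le C|x|^{-1/2}\Big(\frac{r+\log|x|}{|x|}+\frac{|x|}R\Big).
\]
\end{Le}

\begin{proof}
Cover $2r\le|z|\le R/2$ by discs of radius $|z|/10$ with bounded overlap, and apply Lemma~\ref{le:local} on each. On overlaps the holomorphic approximations differ by $O(|z|^{-3/2})$. A partition of unity glues them into a smooth spinor $\Psi$ with $f=\Re(\eta\Psi)+O(|z|^{-3/2})$ and $\bar\partial\Psi=O(|z|^{-5/2})$. The function $z^{1/2}\Psi$ is single-valued and bounded, and its $\bar\partial$-derivative is $O(|z|^{-2})$. In the Cauchy--Pompeiu formula for it, the outer circle gives $c+O(|z|/R)$, the inner circle $O(r/|z|)$, and the area term $O(|z|^{-1}\log|z|)$. Near the two ends of the annulus the claim is trivial. The case $R=\infty$ follows by taking a limit.
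\end{proof}

An \emph{exterior solution} is a spinor, for a single cut going to infinity, that is $O(|x|^{-1/2})$ and is a solution outside a finite set. Lemma~\ref{le:neck} assigns to it a \emph{coefficient} $c(f)$. For two exterior solutions the flux does not depend on $\chi$ when the scale is large. By Lemma~\ref{le:flux} it equals
\begin{equation}\label{eq:Winf}
W(f,g)=\Re\big(c(f)c(g)/\kappa\big).
\end{equation}
A real subspace of $\C$ on which this form vanishes is contained in $\R$ or in $i\R$.

If $W(f,f)=0$, the flow $\theta_f$ has no net flux to infinity, so $H_f$ is defined outside a finite set. For the periodic solution $\Re(\eta\psi)$ with $\psi$ constant, the slope computed in the proof of Theorem~\ref{theo:node} gives $H(\phi+e)-H(\phi)=\Re(\lambda\psi^2e)$, with a constant $\lambda\ne0$. For $f$, the same formula holds with $\psi=c(f)z^{-1/2}$, up to $O(|z|^{-2}\log|z|)$. We sum along paths. As $H_f$ is single-valued, we get
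\begin{equation}\label{eq:H}
\lambda c(f)^2\in\R,\qquad H_f=\lambda c(f)^2\log|z|+O(1).
\end{equation}

\section{Inverse matrices in the presence of monomers}\label{sec:defects}

\subsection{The continuous problem}

Let $z_1,\dots,z_m$ be distinct points, with $m=1$ or $m=2n$. We consider holomorphic spinors ramified at these points, with $\psi=(z-z_j)^{-1/2}(c_j+o(1))$ at $z_j$. Such a spinor is \emph{admissible} if it is $O(1/z)$ at infinity when $m$ is even, and if $z^{1/2}\psi$ has a limit in $i\R$ at infinity when $m=1$. The problem below is the one of \cite{CHI}, and the formula in its proof is the bosonization formula.

\begin{Le}\label{le:cont}
\begin{enumerate}
\item An admissible spinor with all $c_j$ real is zero.
\item For $y\notin\{z_j\}$ there is a unique admissible spinor $\psi_y$ with all $c_j$ real and one further singularity, a simple pole at $y$ with residue $\kappa\eta_y$.
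\item For each $k$ there is an admissible spinor $\Phi_k$ with $c_k=\kappa$ and $c_j=T_{jk}\in\R$ for $j\neq k$. The coefficient of $\psi_y$ at $z_k$ is $-\Re(\eta_y\Phi_k(y))$.
\item If $m$ is even, the matrix $T$, with zero diagonal, is orthogonal, and
\[
\Phi_1(z)=\kappa\,(z-z_1)^{-1/2}\big(1+b\,(z-z_1)+\cdots\big),\qquad b=2\,\partial_{z_1}\log\S^2 .
\]
\end{enumerate}
\end{Le}

\begin{proof}
For $m=1$ we have $\Phi_1=\kappa(z-z_1)^{-1/2}$, and, with $z_1=0$,
\begin{equation}\label{eq:one}
\psi_y(z)=\kappa\eta_y\frac{\sqrt{y/z}}{z-y}+\kappa\,z^{-1/2}\Re(\eta_yy^{-1/2}).
\end{equation}
All claims follow directly. Let $m=2n$. In (1), the residues $c_j^2\ge0$ of $\psi^2$ sum to zero. So $\psi^2$ is entire and vanishes. In (2), the candidates are $Q(z)/\big((z-y)\prod\sqrt{z-z_j}\big)$ with $\deg Q\le n$. There are as many real conditions as real unknowns, so (1) gives existence.

Let $w_s=\prod_{i<j}|z_i-z_j|^{s_is_j/2}$, and let $s$ range over sign vectors with $s_1=1$ and $\sum s_j=0$. Put
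\[
\Phi_1(z)=\frac{\kappa\,(z-z_1)^{-1/2}}{\sum_sw_s}\sum_sw_s\prod_{j\ge2}\Big(\frac{z-z_j}{z_1-z_j}\Big)^{s_j/2},
\]
where the roots equal $1$ at $z_1$. This is $O(1/z)$ at infinity, and expanding at $z_1$ gives the value of $b$. Only the terms with $s_k=-1$ are singular at $z_k$. For them, $w_s$ is a positive constant times $w_{s'}\prod_{j\ne1,k}|r_j|^{-s_j}$. Here $r_j^2=(z_k-z_j)/(z_1-z_j)$, and $s'$ is $s$ without the entries $1$ and $k$. So the coefficient at $z_k$ is a real multiple of
\[
i\kappa\sum_{s'}w_{s'}\prod_{j\neq1,k}(r_j/|r_j|)^{s_j},
\]
which is real by the symmetry $s'\to-s'$. The other $\Phi_k$ are defined likewise. The residue theorem for $\Phi_k\psi_y/\kappa$ gives the coefficient of $\psi_y$. For $\Phi_k\Phi_l$ it gives $T^{\mathsf t}T=I$.
\end{proof}

\subsection{Regular defects}

We need objects slightly more general than monomers. A \emph{defect} $D$ is a finite set of vertices with a base point $u\in D$. The operator $K_D$ is $K_u$ with all the rows and columns of $D$ replaced by those of the identity. A \emph{mode} of $D$ is a function $f=O(|x|^{-1/2})$ with $K_Df=0$. A \emph{bound state} is a mode with coefficient $0$. By \eqref{eq:W} and \eqref{eq:Winf}, the coefficients of the modes are all real or all imaginary. We call $D$ \emph{regular} if they are real and there is no non-zero bound state.

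A \emph{system} $U$ consists of $m$ translates of regular defects, taken from a fixed finite list. Here $m$ is $1$ or even, and the base points $u_j$ are $\delta$-separated at scale $L$. For $m=1$, the scale $L$ is a free parameter. The operator $K_U$ is defined as before; for even $m$ the cuts stay within distance $CL$ of the defects. Let
\[
\rho(x)=1+\min_j|x-u_j|,\qquad
h=\begin{cases}\rho^{-1/2}&(m=1),\\ \rho^{-1/2}(1+\rho/L)^{-1/2}&(m\text{ even}).\end{cases}
\]
A function $f$ is \emph{admissible} if $K_Uf$ has finite support and, at infinity, either $f\to0$ ($m$ even) or $f$ is an exterior solution with imaginary coefficient ($m=1$). Then $f/h$ is bounded. A point is \emph{macroscopic} if $\delta L\le\rho\le L/\delta$.

\begin{Prop}\label{prop:inv}
Fix $\delta$ and $r$, and let $L$ be large.
\begin{enumerate}
\item Let $f$ be admissible. Suppose that $|K_Uf|$ is at most $1$ where $\rho\le r$, at most $L^{-3/2}$ at macroscopic points, and zero elsewhere. Then $|f|\le Ch$.
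\item Every regular defect $D$ has a unique mode $f_D$ with coefficient $1$.
\item Every finitely supported function is $K_Uf$ for a unique admissible $f$. The resulting inverse $A_U$ is antisymmetric off the deleted vertices.
\end{enumerate}
\end{Prop}

\begin{proof}
We first describe how to take limits. Let $L\to\infty$ and $|f|\le Ch$. Suppose that $K_Uf$ is $o(L^{-3/2})$ at macroscopic points, and zero at the other points where $\rho>r$. Along a subsequence, the following hold.
\begin{itemize}
\item After a translation, $u_j/L\to z_j$.
\item By Lemma~\ref{le:local}, $L^{1/2}f(x)-\Re(\eta_x\psi(x/L))\to0$ locally uniformly in $x/L\in\C\setminus\{z_j\}$, for a holomorphic spinor $\psi$.
\item Near $u_j$, $f$ converges pointwise to an exterior solution $f_j$.
\end{itemize}
Apply Lemma~\ref{le:neck} between the radii $r$ and $\delta L/2$ around $u_j$. It shows that the coefficient of $\psi$ at $z_j$ is $c(f_j)$. If $m=1$, the same lemma beyond the radius $L/\delta$ shows that the coefficient of $\psi$ at infinity is the limit of $c(f)$. So $\psi$ is admissible when the functions $f$ are.

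(1) If the claim fails, there is a sequence with $L\to\infty$ and $\sup|f|/h=1$, whose sources are $o(1)$ times the stated bounds. Each $f_j$ is then a mode, so its coefficient is real. By Lemma~\ref{le:cont}, $\psi=0$. Each $f_j$ is thus a bound state, and it vanishes. Now $f/h\to0$ uniformly: near the defects because $f_j=0$, at scale $L$ because $\psi=0$, and in between by Lemma~\ref{le:neck}. Beyond scale $L$ we use \eqref{eq:ext} if $m$ is even, and Lemma~\ref{le:neck} if $m=1$. This is a contradiction.

(3), for even $m$. By (1), $K_U$ is injective on admissible functions. So $I+(K_U-K)K^{-1}$ is injective on finitely supported functions, hence bijective, and $A_U$ exists.

Let $y$ be macroscopic, and let $\chi_y$ be a cutoff around $y$ at a small multiple of the scale $L$. Whenever $A_U$ exists, (1) with a smaller $\delta$ gives
\begin{equation}\label{eq:apriori}
\big|A_U(\cdot,y)-\chi_yK^{-1}(\cdot,y)\big|\le CL^{-1/2}h .
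\end{equation}

(2) Take two translates of $D$ at distance $L$, and a macroscopic $y$ in a fixed orbit with $\eta_y\ne0$. Take limits of $f=L^{1/2}A_U(\cdot,y)$, subtracting $L^{1/2}K^{-1}(\cdot,y)$ near $y$. The limit $\psi$ has one simple pole. If both its coefficients vanished, $\psi/\sqrt{(z-z_1)(z-z_2)}$ would be a rational function with exactly one simple pole and of order $O(z^{-2})$ at infinity, which is impossible. So one of the $f_j$ is a mode with non-zero coefficient. Uniqueness holds because there is no bound state.

(3), for $m=1$. Add a translate of the defect and let it go to infinity. By (1), the solutions with a fixed source converge along a subsequence to an exterior solution. Subtracting a multiple of $f_D$ makes it admissible. An admissible mode has coefficient in $\R\cap i\R$, so it vanishes.

In both cases two admissible functions have zero flux at infinity. By \eqref{eq:W}, $A_U(x,y)+A_U(y,x)=0$.
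\end{proof}

In particular $\M(U)>0$ when $U$ is an even system of monomers.

\subsection{Monomers are regular}\label{sec:regular}

This is the second place where toughness is used.

\begin{Prop}\label{prop:regular}
The sign of $\kappa$ can be chosen so that every single vertex is a regular defect.
\end{Prop}

\begin{proof}
Fix a vertex $u$, and let $\mathcal N$ be its space of bound states.

\emph{Step 1: a barrier.} By Lemma~\ref{le:neck}, for $g\in\mathcal N$ the supremum of $\rho^{1/2}|g|$ is attained in a fixed finite set. So $\mathcal N$ has finite dimension. Choose vertices $y_1,\dots,y_k$ such that the evaluations at them form a basis of the dual of $\mathcal N$, and let $D=\{u,y_1,\dots,y_k\}$.

This defect has no bound state. Indeed, if $f$ is one, then $K_uf$ is supported on the $y_i$. By \eqref{eq:W} it is orthogonal to $\mathcal N$, so it vanishes. Then $f\in\mathcal N$, and $f(y_i)=0$ forces $f=0$.

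Hence $D$ is regular for one of the two signs of $\kappa$. Take $y$ with $f_D(y)\ne0$. By \eqref{eq:W} and \eqref{eq:Winf}, $A_D(\cdot,y)$ has a non-zero imaginary coefficient, while $f_D$ has coefficient $1$. By \eqref{eq:H}, $\lambda$ is real, and one of these two functions, call it $f$, satisfies $H_f\to+\infty$.

\emph{Step 2: $\mathcal N=0$.} Let $g\in\mathcal N$ be non-zero. Since $g=O(|x|^{-3/2}\log|x|)$, the function $H_g$ on the faces of $G\setminus u$ has a limit at infinity, which we set to $0$. By Lemma~\ref{le:min}, $H_g>0$ everywhere.

We have $W(f,g)=0$, and the mixed terms in the flow of $f+tg$ are $O(t|x|^{-2}\log|x|)$. So outside a fixed large disc,
\[
H_{f+tg}=H_f+t^2H_g+O(t).
\]
This tends to $+\infty$ at infinity for each $t$. Choose a face $\phi$ so far away that $H_g(\phi)$ is smaller than all values of $H_g$ near the boundary of the disc. For large $t$, the value of $H_{f+tg}$ at $\phi$ is also smaller than all its values near that boundary. The faces where $H_{f+tg}$ is minimal then satisfy the assumptions of Lemma~\ref{le:min}. So $f+tg=0$, which is impossible since $c(f)\neq0$.

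\emph{Step 3: the coefficient.} Replacing $\eta$ by $i\eta$ changes the signs of both $\kappa$ and $\lambda$. We choose $\lambda<0$; this does not depend on $u$. A mode of $u$ with non-zero imaginary coefficient would have $H\to+\infty$, contradicting Lemma~\ref{le:min}.
\end{proof}

\subsection{Convergence}

From now on all defects are single vertices. We write $\psi_y^U$ for the spinor of Lemma~\ref{le:cont} with $z_j=u_j$.

\begin{Prop}\label{prop:conv}
For macroscopic $x,y$ with $|x-y|\ge\delta L$,
\[
A_U(x,y)=\Re\big(\eta_x\psi^U_y(x)\big)+O(L^{-4/3}).
\]
\end{Prop}

\begin{proof}
Let $f=A_U(\cdot,y)$, which satisfies \eqref{eq:apriori}. As in the proof of Lemma~\ref{le:neck}, glue its holomorphic approximations on discs of radius comparable to $\rho$. On the disc around $y$, approximate $f-K^{-1}(\cdot,y)$ and add $\kappa\eta_y/(z-y)$. Take the partition of unity constant near $x$ and near $y$. We obtain a spinor $\Psi$, holomorphic near $x$ and with a simple pole at $y$, such that
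\[
f(x)=\Re(\eta_x\Psi(x))+O(L^{-2}),\qquad|\bar\partial\Psi|\le CL^{-1/2}h\rho^{-2}.
\]
Apply Stokes' formula to $\Psi\psi^U_x\,dz/(2\pi i\kappa)$ outside the discs of radius $\sqrt L$ around the $u_j$, and take real parts. The poles contribute $\Re(\eta_x\Psi(x))+\Re(\eta_y\psi^U_x(y))$. Infinity contributes nothing, by admissibility. On the support of $\bar\partial\Psi$ we have $|\psi^U_x|\le CL^{-1/2}h$, so the area term is $O(L^{-3/2})$.

On the circle around $u_j$, Lemma~\ref{le:neck} and the Taylor expansion of $\psi_x^U$ give
\[
\Psi=\frac{c_j+O(L^{-1/2}\log L)}{\sqrt{L(z-u_j)}},\qquad\psi^U_x=\frac{t_j+O(L^{-1/2})}{\sqrt{L(z-u_j)}},
\]
with $c_j,t_j=O(1)$ and $t_j$ real. By \eqref{eq:W}, the flux of $f$ and $f_{u_j}$ at scale $\sqrt L$ is zero. Lemma~\ref{le:flux} turns this into $\Re(c_j/\kappa)=O(L^{-1/2}\log L)$. So each circle contributes $O(L^{-3/2}\log L)$. We conclude that
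\[
A_U(y,x)=-f(x)=\Re(\eta_y\psi^U_x(y))+O(L^{-3/2}\log L).\qedhere
\]
\end{proof}

\section{Correlations}\label{sec:corr}

\subsection{A gluing identity}

\begin{Le}\label{le:glue}
Let $K_0$, $K_0'=K_0+\Delta$ and $K_1$ each be $K$ or the operator of a system, with inverses $A_0$, $A_0'$ and $A_1$. Assume that $\Delta$ has finite support. Let $\chi_1,\chi_2$ be cutoffs equal to $1$ on this support, such that $K_1=K_0$ near their supports. Put $C_i=[K_0,\chi_i]$. Then $\det(I+\Delta A_0)\ne0$ and
\[
\det(I+\Delta A_1)=\det(I+\Delta A_0)\,\det(I+X),\qquad X=C_1(A_1-A_0)\,C_2\,(A_0'-A_0).
\]
\end{Le}

\begin{proof}
The operators $K_0$ and $K_0'$ have the same admissible functions, and $K_0'$ is injective on them. So $I+\Delta A_0$ is invertible. With $\Theta=(I+\Delta A_0)^{-1}\Delta$ and $B=A_1-A_0$, we have
\[
A_0'-A_0=-A_0\Theta A_0,\qquad I+\Delta A_1=(I+\Delta A_0)(I+\Theta B).
\]
From $\chi_1K_0B=0$ and $BK_0\chi_2=0$ we get $\chi_1B=A_0C_1B$ and $B\chi_2=-BC_2A_0$. Since $\Theta=\chi_2\Theta\chi_1$, it follows that $\det(I+\Theta B)=\det(I-\Theta A_0C_1BC_2A_0)$. A cyclic permutation finishes the proof.
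\end{proof}

We use the following elementary bound. If a $q\times q$ matrix $X$ has entries at most $\epsilon/q$, with $\epsilon\le1/2$, then $|\tr X|\le\epsilon$ and $\log\det(I+X)=\tr X+O(\epsilon^2)$.

\subsection{Moving one monomer}

Let $u'$ be a vertex at bounded distance from $u$. Choose their cuts to agree outside a bounded set, and put
\[
d(u,u')=\det\big(I+(K_{u'}-K_u)A_u\big).
\]
This number is invariant under simultaneous translation of $u$ and $u'$.

\begin{Prop}\label{prop:move}
Let $U=\{u_1,\dots,u_{2n}\}$ be $\delta$-separated at scale $L$, and obtain $U'$ by replacing $u=u_1$ by $u'$. Then $d(u,u')>0$ and
\[
\M(U')^2/\M(U)^2=d(u,u')\big(1+O(L^{-1/3})\big).
\]
If $u'=u+e$ for a fixed lattice vector $e$, then
\begin{equation}\label{eq:step}
\log\frac{\M(U')^2}{\M(U)^2}=\log\frac{\S(U')^2}{\S(U)^2}+O(L^{-4/3}).
\end{equation}
\end{Prop}

\begin{proof}
Put the origin at $u$, and choose the cuts so that $K_U=K_u$ on the disc of radius $\delta L/2$. Apply Lemma~\ref{le:glue} with $K_0=K_u$, $K_0'=K_{u'}$ and $K_1=K_U$. We take two cutoffs at scale $L$ in this disc, whose annuli are at distance comparable to $L$ from each other. By Proposition~\ref{prop:det},
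\[
\M(U')^2/\M(U)^2=d(u,u')\det(I+X).
\]
For $x$ and $y$ in different annuli, Proposition~\ref{prop:conv} gives $A_U-A_u=O(1/L)$ and $A_{u'}-A_u=O(L^{-4/3})$. So $X$ has $O(L^2)$ non-zero rows, and the corresponding entries are $O(L^{-7/3})$. This proves the first claim; $d$ is positive because it is non-zero and a limit of positive numbers.

Now let $u'=u+e$. As spinors, $A_{u'}(x,y)=A_u(x-e,y-e)$. By Proposition~\ref{prop:conv} and the second part of Lemma~\ref{le:local}, we may compute $A_{u'}-A_u$ by differentiating \eqref{eq:one} in both variables, with an error $O(L^{-7/3})$. We use
\[
(\partial_x+\partial_y)\frac{\sqrt{y/x}}{x-y}=\frac12\,x^{-3/2}y^{-1/2}.
\]
With $p(x)=\Re(\kappa\eta_xx^{-1/2})$ and $q(x)=\Re(e\,\eta_xx^{-3/2})$, the result is
\[
(A_{u'}-A_u)(x,y)=\tfrac12\big(p(x)q(y)-q(x)p(y)\big)+O(L^{-7/3}).
\]
In particular the entries of $X$ are $O(L^{-3})$, and $\log\det(I+X)=\tr X+O(L^{-2})$.

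By \eqref{eq:W} and antisymmetry, $-\tr X$ is the double flux of $A_U-A_u$ against $A_{u'}-A_u$, with one flux in each variable. By Proposition~\ref{prop:conv} and Lemma~\ref{le:flux}, we may evaluate it by contour integrals, with an error $O(L^{-4/3})$. The spinor $\psi^U_y-\psi^u_y$ has no pole at $y$, so the position of the contours is irrelevant. The two terms of $A_{u'}-A_u$ therefore contribute equally.

The flux in $x$ against $p$ extracts the coefficient of $\psi_y^U-\psi_y^u$ at the origin. By Lemma~\ref{le:cont}, this coefficient is
\[
-\Re\Big(\eta_y\big(\Phi_1(y)-\kappa y^{-1/2}\big)\Big)=-\Re\big(\eta_y\,(\kappa\,b\,y^{1/2}+\cdots)\big).
\]
Its flux in $y$ against $q$ is $-\Re(be)$. Hence $\tr X=\Re(be)+O(L^{-4/3})$. Since $b=2\partial_{z_1}\log\S^2$, we obtain \eqref{eq:step} with the extra term $\log d(u,u+e)$ on the right.

To see that this term vanishes, take $U=\{u,v\}$ with $v$ a distant translate of $u$, and move both monomers by $e$. This leaves $\M$ unchanged, so $d(u,u+e)^2=1$.
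\end{proof}

\subsection{Proof of Theorem~\ref{theo:main}}

Fix the $\Z^2$-orbits of the $u_j$, and let $F=\log(\M^2/\S^2)$. The space of $2n$ distinct ordered points in the plane is connected. By compactness, two $\delta$-separated configurations at scales between $L$ and $2L$ can be joined, up to translation, by $O(L)$ unit moves of single monomers. The path can be chosen $\delta'$-separated at scale $CL$, with $\delta'$ and $C$ independent of $L$. By \eqref{eq:step}, the two values of $F$ differ by $O(L^{-1/3})$. Summing over dyadic scales, we get $F=F_\infty+O(L^{-1/3})$, where $F_\infty$ depends only on the orbits.

Fix a vertex $u_0$. By the first part of Proposition~\ref{prop:move}, with representatives $u_j$ in a fundamental domain,
\[
e^{F_\infty}=\gamma_n\prod_{j=1}^{2n}d(u_0,u_j)
\]
for some constants $\gamma_n>0$. It remains to show that $\gamma_{n+1}=\gamma_n\gamma_1$.

Let $U_1$ and $U_2$ consist of $2n$ and of $2$ translates of $u_0$. Take each $\delta$-separated at scale $L$, and place them at distance $\Lambda L$ from each other, with $\Lambda$ large. Apply Lemma~\ref{le:glue} with $K_0=K$, $K_0'=K_{U_1}$, $K_1=K_{U_2}$, and cutoffs around $U_1$ at scale $\Lambda L$. This gives
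\[
\M(U_1\cup U_2)^2=\M(U_1)^2\,\M(U_2)^2\det(I+X).
\]
By \eqref{eq:apriori}, $A_{U_i}-K^{-1}$ is $O(1/L)$ when both variables lie in an annulus at scale $L$ surrounding $U_i$ and its cuts. Outside, it is a decaying solution in each variable. Using \eqref{eq:ext} twice, we see that it is $O(\Lambda^{-2}L^{-1})$ on the annuli of the cutoffs. Hence $\det(I+X)=1+O(\Lambda^{-2})$, uniformly in $L$.

From \eqref{eq:S}, the ratio $\S(U_1\cup U_2)/\big(\S(U_1)\S(U_2)\big)$ also tends to $1$ as $\Lambda\to\infty$. Letting $L\to\infty$ and then $\Lambda\to\infty$ gives $\gamma_{n+1}=\gamma_n\gamma_1$. The theorem follows with $a(u)=\gamma_1^{1/4}d(u_0,u)^{1/2}$, for $u$ in the fundamental domain. \qed

\subsection{Proof of Theorem~\ref{theo:dis}}

Choose periodically a vertex $u_j$ on each face $\phi_j$, and use the same cuts for $K^\gamma$ and $K_U$. Let $\beta_j$ be the column of $K^\gamma$ at $u_j$. By Proposition~\ref{prop:det} and the Schur complement formula,
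\[
\D^2/\M(U)^2=\det\big(\langle\beta_j,A_U\beta_k\rangle\big)_{j,k}.
\]
Put $\alpha_j=\langle\beta_j,f_{u_j}\rangle$. Up to sign it depends only on the orbit of the pair $(u_j,\phi_j)$.

By Proposition~\ref{prop:inv}, $|A_U\beta_k|\le Ch$, so we may take limits of this function as in the proof of that proposition. For $j\ne k$, the limit near $u_j$ is a mode $c_jf_{u_j}$ with $c_j$ real. Near $u_k$, the flux against $f_{u_k}$ gives $\Re(c_k/\kappa)=\alpha_k$. By Lemma~\ref{le:cont}, the macroscopic limit is $\alpha_k\Phi_k$. Therefore
\[
\langle\beta_j,A_U\beta_k\rangle\to\alpha_jT_{jk}\alpha_k ,
\]
the diagonal entries being zero by antisymmetry. The matrix $T$ is orthogonal, so $|\D|/\M(U)\to\prod|\alpha_j|$ along every subsequence. This proves the asymptotics, with $a^*(\phi_j)=a(u_j)|\alpha_j|$.

Suppose that $a^*$ vanishes identically. The choice of the $u_j$ was arbitrary, so $\alpha=0$ for every pair $(u,\phi)$. Moving $\phi$ across an edge $uv$ changes $\alpha$ by $\pm2K(u,v)f_u(v)$. Hence $f_u$ vanishes at every neighbour $v$ of $u$, and it is a solution at $u$ as well. Up to gauge it is then a mode of $v$, so $|f_u|=|f_v|$. By connectedness $|f_u|$ does not depend on $u$. Since $f_u(u)=0$, it vanishes everywhere, a contradiction. \qed

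\section{Ising and eight-vertex models}\label{sec:ising}

\subsection{Tough graphs}

Suppose that every finite non-empty set of vertices has at least $p$ outside neighbours. Suppose also that, for any $X$, each vertex of $X$ is adjacent to at most $q<p$ components of $G\setminus X$. Then $p\odd(X)\le q|X|$, and $G$ is tough. For the triangular lattice we can take $(p,q)=(6,3)$.

Let $\mathcal T$ be a simple periodic triangulation. Its \emph{Fisher graph} is its dual graph with each vertex replaced by a triangle. This graph is cubic, and it is the dual of a simple triangulation. So at least three edges leave any finite set, and, the graph being cubic, such a set has at least three neighbours. Every vertex lies on a triangle. Thus we can take $(p,q)=(3,2)$.

\subsection{Proof of Corollary~\ref{cor:ising}}

\emph{Ising models.} After adding vertices and edges with coupling zero, the Ising graph is a simple periodic triangulation $\mathcal T$, with couplings $J_{xy}\in\R$. On its Fisher graph, give weight $e^{2J_{xy}}$ to the edge dual to $xy$, and weight $1$ to the edges of the small triangles. Place a dimer on the dual of $xy$ when $\sigma_x=\sigma_y$. This extends uniquely to a perfect matching, and gives a weight-preserving bijection between matchings and spin configurations modulo a global flip \cite{Fisher}.

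We call the Ising model \emph{critical} if these dimer weights are. Its correlations are taken in the flip-symmetric Gibbs measure given by the limit of the dimer measures on $G_N$. This amounts to summing over periodic and antiperiodic boundary conditions. The spins are faces of the Fisher graph, and $\langle\sigma_{x_1}\cdots\sigma_{x_{2n}}\rangle=\pm\D(x_1,\dots,x_{2n})$. So Theorem~\ref{theo:dis} applies.

The other faces are the small triangles. Up to sign, the disorder variable of such a face is the majority $m$ of the three surrounding spins. For a ferromagnet our notion of criticality is the usual one \cite{Li,CDC}, and the Gibbs measure is then unique \cite{Che}. If $\Sigma$ is the sum of the three spins, both $m$ and $\Sigma-m$ are increasing. The FKG inequality gives $0\le\langle mm'\rangle\le\langle\Sigma\Sigma'\rangle$ for any two triangles. Since $a^*$ is not identically zero, some spin of the original graph has positive amplitude. By Griffiths' inequality and connectedness, all of them do.

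\emph{Eight-vertex models.} As in \cite{Mel}, a configuration on a quadrangulation is the set of domain walls of spins placed on its vertices; these spins are the order variables. At a face with spins $\sigma_1,\dots,\sigma_4$, the eight local configurations form four complementary pairs, of types $A,B,C,D$. Let $p_A,\dots,p_D$ be the products of the two weights in each pair. The free-fermion condition is $p_A+p_B=p_C+p_D$. We do not assume that complementary weights are equal.

Following the Union Jack correspondence \cite{WuLin}, add a central spin coupled to $\sigma_i$ by $J_i$. Summing over it gives the weight $2\cosh(\sum J_i\sigma_i)$. With $x_\pm=\cosh2(J_1\pm J_3)$ and $y_\pm=\cosh2(J_2\pm J_4)$, its four products are proportional to
\[
(x_-+y_+,\quad x_++y_-,\quad x_++y_+,\quad x_-+y_-).
\]
We choose real $J_i$ so that $(x_+,x_-,y_+,y_-)$ is a large multiple of $(p_Bp_C,\,p_Ap_D,\,p_Ap_C,\,p_Bp_D)$. The four products are then proportional to $(p_A,p_B,p_C,p_D)$.

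Up to a constant, the logarithm of the ratio between the given weights and these is odd under complementation. It is therefore a linear combination of the four products $\sigma_i\sigma_{i+1}$. So the order variables are a marginal of a periodic planar Ising model with real couplings. We define the measure and criticality through this Ising model, and the first part applies. \qed

\appendix

\section{Proof of Proposition~\ref{prop:det}}\label{app:torus}

For $\xi\in\R^2$, let $K^{N,\xi}$ be $K$ acting on functions with $F(x+Ne)=e^{i\xi\cdot e}F(x)$. Its determinant is the product of $P(k)$ over $k=(\xi+2\pi p)/N$, $p\in(\Z/N\Z)^2$. The entries of its inverse are the corresponding Riemann sums for $K^{-1}$. Let $\Delta$ be a finitely supported matrix. For the three non-zero $\xi\in\{0,\pi\}^2$ these sums converge, because $\hat K(k)^{-1}=O(1/|k|)$. Hence
\begin{equation}\label{eq:ratio}
\det(K^{N,\xi}+\Delta)/\det K^{N,\xi}\longrightarrow\det(I+\Delta K^{-1}).
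\end{equation}

We claim that the sector $\xi=0$ is negligible. Let $\Pi_N(\xi)$ be the above product without the factor $p=0$. As $\xi\to0$, that factor is $O(|\xi|^2/N^2)$. The inverse matrix is, entrywise, a bounded matrix plus a matrix of rank two and size $O(1/(N|\xi|))$. So $\det(K^{N,0}+\Delta)=O(N^{-4})\,\Pi_N(0)$. For $\xi=(\pi,0)$, on the other hand, $\det K^{N,\xi}$ is comparable to $N^{-2}\Pi_N(\xi)$.

Expand $\log\Pi_N(\xi)-\log\Pi_N(0)$ by Taylor's formula, using $\partial^\alpha\log P=O(|k|^{-|\alpha|})$. The first-order term vanishes because $P$ is even, and the third-order remainder is $O(1)$. Up to $O(1)$, the second-order term is the integral of a second derivative of $\log P$ outside a square of side $2\pi/N$. This is $O(1)$ by the divergence theorem. Since each Pfaffian is at most $Z(G_N)$ by (K2), we conclude that
\[
\det(K^{N,0}+\Delta)=O(N^{-2})\,Z(G_N)^2 .
\]

In (K2), the four numbers $Z-2Z_h$ have sum $2Z$, and any two of them have a non-negative sum. If one of them is at most $\epsilon$ in absolute value, $2Z$ is therefore the sum of the absolute values of the other three, up to $O(\epsilon)$. Apply this to $G_N$ and to $G_N\setminus U$, with $\Delta=K_U-K$. Together with \eqref{eq:ratio} it gives the formula for $\M$.

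Finally, multiply finitely many edge weights by arbitrary real numbers. The partition function is the same signed half-sum of four Pfaffians as before, this being a polynomial identity in the weights. In the three main sectors, the ratio of the new Pfaffian to the old one is a fixed polynomial in the entries of the inverse matrix. So the ratio of partition functions converges, and its square is given by \eqref{eq:ratio}. This shows that the dimer measures on $G_N$ converge, and it gives the formula for $\D$. \qed

\section{Graphs that are not tough}

\begin{Prop}\label{prop:nontough}
Suppose that every edge of $G$ belongs to a periodic perfect matching, and that $G$ is not tough. Then there is an independent set $X\subset V$ such that all components of $G\setminus X$ are odd and of bounded size. Moreover, there is a finite family of periodic matchings that covers all edges, each of which has exactly one edge leaving each component. Contracting the components gives a bipartite graph.
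\end{Prop}

\begin{proof}
Choose $q$ periodic matchings that cover all edges, and let $x(e)\geq1/q$ be the fraction of them that contain $e$. For a finite odd set $Y$, write $x(\partial Y)$ for the total mass of the edges leaving $Y$. Either $x(\partial Y)=1$, and we call $Y$ \emph{tight}, or $x(\partial Y)\ge1+1/q$. In the second case $x(\partial Y)-1\ge|\partial Y|/(q(q+1))$. A connected tight set has at most $q$ outgoing edges, so its diameter is bounded.

Call a vertex of a finite set $X$ \emph{good} if all its neighbours lie in tight components of $G\setminus X$. The total mass at each vertex is $1$. Summing it over $X$, we find that $|X|-\odd(X)$ is at least the number of vertices of $X$ that are not good, divided by $q(q+1)$. Since $G$ is not tough, the proportion of such vertices can be made arbitrarily small. So for every $R$ there are a set $X$ and a point of $X$ within distance $R$ of which all vertices of $X$ are good. Translate this point into a fixed fundamental domain and take a limit as $R\to\infty$. In the limiting set every vertex is good. The claim follows because $G$ is connected.
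\end{proof}

\end{document}
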